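\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\cpc}{Cap}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{On the isoperimetric inequality for logarithmic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that among compact subsets of $\R^{d}$ of a given volume, balls have the least logarithmic capacity. For $d = 2$ this is a classical theorem. For $d \geq 3$, logarithmic potentials violate the maximum principle and the usual symmetrisation proofs break down. To our knowledge, the problem was open in all these dimensions.

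We obtain the same conclusion for the Riesz $s$-capacity when $-2 < s \leq \max\{0,d - 4\}$. The range $\max\{0,d - 4\} < s < d - 2$ remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Capacities and previous results on their minimisers}\label{s:background}
Let $d \geq 2$ and $-2 < s < d$. For $r > 0$, write
\[ k_{s}(r) := \frac{r^{-s}}{s} \quad (s \neq 0), \qquad k_{0}(r) := -\log r, \]
and let $k_{s}(0) := k_{s}(0+)$. All these kernels are strictly decreasing. The \emph{$s$-potential} and \emph{$s$-energy} of a compactly supported probability measure $\mu$ on $\R^{d}$ are
\[ U_{s}\mu(x) := \int k_{s}(|x - y|) \, d\mu(y) \quad \text{and} \quad \cE_{s}(\mu) := \int U_{s}\mu \, d\mu. \]
For a non-empty compact set $K \subset \R^{d}$, let $V_{s}(K)$ be the infimum of $\cE_{s}(\mu)$ over the probability measures on $K$. The \emph{Riesz $s$-capacity} and the \emph{logarithmic capacity} of $K$ are
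\[ \cpc_{s}(K) := (sV_{s}(K))^{-1/s} \quad (s \neq 0), \qquad \cpc_{0}(K) := e^{-V_{0}(K)}. \]
In all cases $\cpc_{s}$ is a strictly decreasing function of $V_{s}$, and $\cpc_{s}(\lambda K) = \lambda \cpc_{s}(K)$ for $\lambda > 0$.

Let $K^{\ast}$ be a closed ball with the same Lebesgue measure as $K$. The \emph{isoperimetric problem for capacity} asks whether
\begin{equation}\label{iso} \cpc_{s}(K) \geq \cpc_{s}(K^{\ast}). \end{equation}
The capacities $\cpc_{s}$ of planar and spatial sets were studied by P\'olya and Szeg\H{o} \cite{PS31} in 1931. The question \eqref{iso} for general Riesz capacities was raised by Mattila \cite{Ma}, and it is part of the system of conjectures of Clark and Laugesen \cite{CL}. We know of the following results.

\begin{itemize}
\item[(a)] For $s = d - 2$, the inequality \eqref{iso} goes back to Carleman \cite{Ca} in the plane and to Szeg\H{o} \cite{Sz} in space, see also \cite{PS51}. Here the capacity is expressed by a Dirichlet integral, which decreases under symmetrisation.

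\item[(b)] For $d - 2 < s < d$, it was proved by Watanabe \cite{Wa}, and by other methods by Betsakos \cite{Be} and M\'endez-Hern\'andez \cite{MH}. These proofs rest on the fact that the kernel is the Green function of a stable process.

\item[(c)] For $s \leq -1$, the function $x \mapsto |x|^{-s}$ is convex on $\R^{d}$, and Steiner symmetrisation can be applied directly to the energy. We claim no novelty in this range. See \cite{BCH,CL}, and the recent paper \cite{Fan}, for extremal problems with negative exponents.

\item[(d)] Laugesen \cite{La} proved that a set with an irreducible symmetry group minimises Riesz capacity among its suitably normalised linear images.

\item[(e)] For every $s$, the inequality \eqref{iso} holds up to a constant. One tests $V_{s}(K)$ with the normalised Lebesgue measure on $K$, and applies the Riesz rearrangement inequality. If $K \subset \R^{3}$ has the volume of the unit ball, this gives $\cpc_{0}(K) \geq 2e^{-3/4}$, whereas \eqref{iso} predicts $2e^{-1/2}$.
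\end{itemize}

For $d \geq 3$, we are not aware of any exponent $s \in (-1,d - 2)$ for which \eqref{iso} was known. In this range the kernel is strictly superharmonic, and the maximum principle behind (a)--(b) is false. Also, the equilibrium measure of the ball lives on the sphere, so it is far from being a symmetric decreasing function. This is the reason for the loss in (e).

\subsection{New results}
Our main result settles the problem for logarithmic capacity in every dimension, and for a range of Riesz capacities.

\begin{thm}\label{main}
Let $d \geq 2$ and $-2 < s \leq \max\{0,d - 4\}$. If $K \subset \R^{d}$ is compact and $|K| > 0$, then
\[ \cpc_{s}(K) \geq \cpc_{s}(K^{\ast}). \]
If equality holds, then $K$ agrees with a ball up to a set of Lebesgue measure zero.
\end{thm}

For instance, every compact set $K \subset \R^{3}$ satisfies the sharp inequality
\[ \cpc_{0}(K) \geq \frac{2}{\sqrt{e}} \left( \frac{3|K|}{4\pi} \right)^{1/3}. \]

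\begin{remark}
Theorem \ref{main} does not settle \eqref{iso} for all Riesz capacities. Together with (a)--(b), it leaves open the exponents $0 < s < 1$ in $\R^{3}$, and $d - 4 < s < d - 2$ in $\R^{d}$ for $d \geq 4$.
\end{remark}

\begin{notation}
We write $B \subset \R^{d}$ for the open unit ball, $S := \partial B$, and $\sigma$ for the normalised surface measure on $S$. If $M$ is a symmetric matrix and $e \in \R^{d}$, then $M[e] := \langle Me,e \rangle$. The push-forward of a measure $\mu$ under a map $T$ is denoted $T\mu$.
\end{notation}

Theorem \ref{main} yields a sharp bound for the level sets of logarithmic potentials.

\begin{cor}\label{cor1}
Let $\mu$ be a compactly supported probability measure on $\R^{d}$ with finite logarithmic energy. Then
\[ |\{U_{0}\mu \geq \lambda\}| \leq |B| \exp \big( d \, [\cE_{0}(\mu) + \cE_{0}(\sigma) - 2\lambda] \big), \qquad \lambda \in \R. \]
Equality holds for $\mu = \sigma$ and $\lambda = \cE_{0}(\sigma)$.
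\end{cor}

The case $s \leq 0$ of Theorem \ref{main} will be deduced from the next statement, which is the main technical result of the paper. It says that the sphere can be mapped into any set with the volume of the ball, in such a way that the chords become longer in the sense of a weighted geometric mean.

\begin{thm}\label{mainTechnical}
Let $d \geq 2$, and let $w \in C^{1}((0,2])$ be bounded and strictly positive. Let $K \subset \R^{d}$ be compact with $|K| = |B|$. Then there is a Borel map $T \colon S \to K$ such that
\begin{equation}\label{expansion} D_{w}(T) := \iint w(|x - y|) \log \frac{|T(x) - T(y)|}{|x - y|} \, d\sigma(x) \, d\sigma(y) \geq 0, \end{equation}
and the integral converges absolutely. If $|K \triangle B'| > 0$ for every ball $B'$, then $T$ can be chosen so that $D_{w}(T) > 0$.
\end{thm}

For $0 < s \leq d - 4$ we use a different and shorter argument, in the spirit of Talenti's comparison theorem \cite{Ta}. It gives more than \eqref{iso}: volume can be replaced by Newtonian capacity. This is a case of the problem on capacity ratios studied in \cite{CL}.

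\begin{thm}\label{ratio}
Let $d \geq 5$ and $0 < s \leq d - 4$. Then every non-empty compact set $K \subset \R^{d}$ satisfies
\[ \frac{\cpc_{s}(K)}{\cpc_{s}(\bar{B})} \geq \frac{\cpc_{d - 2}(K)}{\cpc_{d - 2}(\bar{B})}. \]
\end{thm}

Theorem \ref{main} and Corollary \ref{cor1} are derived from Theorems \ref{mainTechnical} and \ref{ratio} in Section \ref{s:mainProof}. Theorem \ref{ratio} is proved in Section \ref{s:ratio}.

\subsection{Proof of Theorem \ref{mainTechnical}: an outline}\label{s:outline}
Our argument has a parallel in the paper \cite{DO} of D\k{a}browski and Orponen on the regularity of logarithmic equilibrium measures on curves in $\R^{d}$. They meet the same obstacle, the missing maximum principle, and replace it by convexity in one real variable. For a curve parametrised by $\Gamma$, they split the kernel $-\log |\Gamma(x) - \Gamma(y)|$ as $P + R$. In the \emph{principal kernel} $P$, the increment of $\Gamma$ is replaced by an average of its derivative, and the convexity of $-\log$ on the half-line can be exploited. The \emph{remainder} $R$ is harmless because it is smoother.

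Our proof can be phrased as a similar splitting, on all the chords of the ball at once. Let $T \colon \bar{B} \to K$ be the gradient of a convex function, and pretend that $T$ is smooth. The restriction of $T$ to a chord $[y,x]$ with direction $e$ is a curve in $\R^{d}$. Its component in direction $e$ is increasing, with derivative $DT[e]$. By the convexity of $-\log$,
\begin{equation}\label{naive} -\log |T(x) - T(y)| \leq -\log |x - y| - \frac{1}{|x - y|} \int_{[y,x]} \log DT[e] \, d\cH^{1}. \end{equation}
The right hand side is a first candidate for the principal kernel. In contrast with \cite{DO}, the remainder is now harmless because it has a sign. Moreover, we are free to choose the map $T$.

Next, integrate \eqref{naive} over all chords, and look at the chords passing through a fixed point $z \in B$. If their directions were isotropically distributed, the average of $\log DT(z)[e]$ would be at least $d^{-1}\log \det DT(z)$. A volume preserving map $T$ would then finish the proof. But the directions are not isotropic. For $d = 3$ and $w \equiv 1$, each chord through $z$ is weighted by the reciprocal of its length, and the anisotropy is unbounded as $z$ approaches $S$.

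The observation which saves the argument is that the second moments of the directions form a \emph{divergence free} matrix field $\Sigma(z)$. Being also rotation invariant, $\Sigma$ is a multiple of the cofactor matrix of $DT_{0}$, for an explicit radial map $T_{0} \colon \bar{B} \to \bar{B}$ which fixes $S$ pointwise (Proposition \ref{modelProp}). In the metric given by $DT_{0}(z)$, the directions through $z$ are exactly isotropic. We therefore compare $T$ with $T_{0}$, rather than with the identity. We choose $T$ with $\det DT = \det DT_{0}$ (Section \ref{s:transport}), and we take the average in \eqref{naive} with the weight $DT_{0}[e]$ (Section \ref{s:decomposition}).

Several ingredients have predecessors. Monotone maps with prescribed Jacobian appear in Gromov's proof of the isoperimetric inequality \cite{MS}, and we use those of Brenier \cite{Br} and McCann \cite{Mc}. On the real line, the convexity of logarithmic energy along monotone maps was used by Blower \cite{Bl}. Serre \cite{Se} paired divergence free positive matrix fields with Brenier maps, and identified cofactor matrices as extremal cases of the resulting inequalities. Averaging over isotropic families of directions is central in Barthe's work \cite{Ba} on the Brascamp--Lieb inequality, and in the result \cite{La} on linear images mentioned in (d).

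\subsection{Further research}
The following questions are left open.
\begin{enumerate}
\item Prove \eqref{iso} for $\max\{0,d - 4\} < s < d - 2$. Remark \ref{rem:limit} indicates the step where our transport argument needs $s \leq 0$.
\item Is there a quantitative version of Theorem \ref{main} for logarithmic capacity in $\R^{3}$, where the deficit controls the square of the Fraenkel asymmetry?
\item Does Theorem \ref{ratio} hold for $d = 3$ and $s = 0$?
\end{enumerate}

\section{Preliminaries}\label{s:preliminaries}

\subsection{Classical potential theory}
If $V_{s}(K) < \infty$, the infimum defining $V_{s}(K)$ is attained by a unique measure, the \emph{$s$-equilibrium measure} of $K$. For this fact and the next theorem, see \cite[Chapter 4]{BHS} and \cite[Chapters I--II]{Lk}. Negative exponents are treated in \cite{Bj}.

\begin{thm}\label{classical}
Let $d \geq 2$.
\begin{itemize}
\item[(i)] For $-2 < s \leq d - 2$, the $s$-equilibrium measure of $\bar{B}$ is $\sigma$, and $U_{s}\sigma \geq \cE_{s}(\sigma)$ on $\bar{B}$.
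\item[(ii)] If $\mu,\nu$ are compactly supported probability measures with finite logarithmic energy, then $2\int U_{0}\mu \, d\nu \leq \cE_{0}(\mu) + \cE_{0}(\nu)$.
\item[(iii)] If $d \geq 3$, and $\omega$ is the $(d - 2)$-equilibrium measure of a compact set $F$ with $\cpc_{d - 2}(F) > 0$, then
\[ \int |x - y|^{2 - d} \, d\omega(y) \leq \cpc_{d - 2}(F)^{2 - d}, \qquad x \in \R^{d}. \]
\end{itemize}
\end{thm}

For $d \geq 3$, Newton's formula reads
\begin{equation}\label{newton} \int |x - y|^{2 - d} \, d\sigma(y) = \min\{1,|x|^{2 - d}\}, \end{equation}
so $\cpc_{d - 2}(\bar{B}) = 1$. We will need the Newtonian case of \eqref{iso}.

\begin{thm}[\cite{Sz,PS51,FMP}]\label{szego}
Let $d \geq 3$, and let $F \subset \R^{d}$ be compact with $|F| > 0$. Then $\cpc_{d - 2}(F) \geq (|F|/|B|)^{1/d}$. If equality holds, then $F$ is a ball up to a null set.
\end{thm}

The equality statement follows, for example, by applying the stability estimate of \cite{FMP} to the open $\epsilon$-neighbourhoods of $F$ and letting $\epsilon \to 0$.

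\subsection{Optimal transport}
The following theorem combines results of Brenier \cite{Br} and McCann \cite[Theorem 4.4]{Mc} with Alexandrov's theorem on convex functions. See also \cite[Theorems 2.12 and 4.8]{Vi}.

\begin{thm}\label{brenier}
Let $K \subset \R^{d}$ be compact, and let $\rho \in L^{1}(B)$ be positive a.e., with $\int_{B} \rho = |K|$. Then there is a convex function $\psi \colon B \to \R$ such that $\nabla \psi$ pushes $\rho \, dz$ forward to Lebesgue measure on $K$. For a.e. $z \in B$, there is a positive definite symmetric matrix $A(z)$ such that
\begin{equation}\label{taylor} \psi(z + h) = \psi(z) + \langle \nabla \psi(z),h \rangle + \tfrac{1}{2}A(z)[h] + o(|h|^{2}), \qquad h \to 0, \end{equation}
and $\det A(z) = \rho(z)$.
\end{thm}

No regularity of $K$ or $\psi$ beyond this will be used.

\subsection{Integration over chords}
For distinct $x,y \in S$, write $e_{xy} := (x - y)/|x - y|$. For $z \in B$ and $e \in S$, the chord through $z$ with direction $e$ has length
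\begin{equation}\label{defL} L(z,e) := 2\sqrt{1 - |z|^{2} + \langle z,e \rangle^{2}} \in (0,2]. \end{equation}
Thus $L(z,e_{xy}) = |x - y|$ for $z \in [y,x] \cap B$. The next formula is standard in integral geometry.

\begin{lemma}\label{chordLemma}
There is a constant $c_{d} > 0$ such that, for all Borel functions $F \colon B \times S \to [0,\infty]$,
\begin{multline*} \iint \int_{[y,x]} F(z,e_{xy}) \, d\cH^{1}(z) \, d\sigma(x) \, d\sigma(y) \\ = c_{d} \int_{B} \int_{S} F(z,e)L(z,e)^{d - 3} \, d\sigma(e) \, dz. \end{multline*}
In particular, a Lebesgue null subset of $B$ meets $(\sigma \times \sigma)$-almost every chord in a set of zero length.
\end{lemma}

\begin{proof}
Parametrise the pairs of distinct points of $S$ by
\[ x = \xi + \tfrac{L}{2}e, \qquad y = \xi - \tfrac{L}{2}e, \]
where $e \in S$, $\xi \in e^{\perp} \cap B$, and $L = 2\sqrt{1 - |\xi|^{2}}$. We claim that
\begin{equation}\label{pairMeasure} d\sigma(x) \, d\sigma(y) = c_{d} \, L^{d - 3} \, d\cH^{d - 1}(\xi) \, d\sigma(e). \end{equation}
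Both measures are invariant under $O(d)$, which acts transitively on the pairs with a fixed distance $L$. So it suffices to compare the distributions of $L$.

Under $\sigma \times \sigma$, the variable $t = \langle x,y \rangle = 1 - L^{2}/2$ has density proportional to $(1 - t^{2})^{(d - 3)/2}$. Hence the density of $L$ is proportional to $L^{d - 2}(4 - L^{2})^{(d - 3)/2}$. Under the measure on the right of \eqref{pairMeasure}, the variable $p = |\xi|$ has density proportional to $L^{d - 3}p^{d - 2}$. Since $4p^{2} = 4 - L^{2}$, this leads to the same density for $L$, and \eqref{pairMeasure} follows.

For fixed $e$, the chords with direction $e$ foliate $B$, and $d\cH^{1} \, d\cH^{d - 1}(\xi) = dz$. Now apply Fubini's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{main} assuming Theorems \ref{mainTechnical} and \ref{ratio}}\label{s:mainProof}
By scaling, we may assume that $|K| = |B|$.

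Suppose first that $-2 < s \leq 0$. We claim that
\begin{equation}\label{tangent} k_{s}(r') \leq k_{s}(r) - r^{-s}\log \frac{r'}{r}, \qquad r,r' > 0. \end{equation}
For $s = 0$ this is an identity. For $s < 0$ it is a restatement of $t^{-s} \geq 1 - s\log t$ with $t = r'/r$.

Apply Theorem \ref{mainTechnical} with the bounded weight $w(r) := r^{-s}$. Since the integral in \eqref{expansion} converges absolutely, $T(x) \neq T(y)$ for almost all pairs. We may therefore use \eqref{tangent} with $r = |x - y|$ and $r' = |T(x) - T(y)|$. As $T\sigma$ is a probability measure on $K$, Theorem \ref{classical}(i) gives
\[ V_{s}(K) \leq \cE_{s}(T\sigma) \leq \cE_{s}(\sigma) - D_{w}(T) = V_{s}(\bar{B}) - D_{w}(T). \]
Thus $\cpc_{s}(K) \geq \cpc_{s}(\bar{B})$. The inequality is strict unless $K$ is a ball up to a null set.

If $0 < s \leq d - 4$, then Theorems \ref{ratio} and \ref{szego} yield
\[ \frac{\cpc_{s}(K)}{\cpc_{s}(\bar{B})} \geq \cpc_{d - 2}(K) \geq 1, \]
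and the equality case follows from the one in Theorem \ref{szego}. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $F \subset \{U_{0}\mu \geq \lambda\}$ be compact with $|F| > 0$, and let $\nu$ be its logarithmic equilibrium measure. By Theorem \ref{classical}(ii) and Theorem \ref{main},
\[ 2\lambda \leq 2\int U_{0}\mu \, d\nu \leq \cE_{0}(\mu) + V_{0}(F) \leq \cE_{0}(\mu) + \cE_{0}(\sigma) - \frac{1}{d}\log \frac{|F|}{|B|}. \]
The bound follows by taking the supremum over $F$. For $\mu = \sigma$ and $\lambda = \cE_{0}(\sigma)$, the bound equals $|B|$, and the level set contains $\bar{B}$ by Theorem \ref{classical}(i).
\end{proof}

\section{The maps $T_{0}$ and $T$}\label{s:maps}

In Sections \ref{s:maps}--\ref{s:decomposition}, the weight $w$ and the set $K$ are as in Theorem \ref{mainTechnical}.

\subsection{The model map}\label{s:model}
Write $m(L) := w(L)L^{d - 4}$. For $z \in B$, define a finite measure $\tau_{z}$ on $S$, and its matrix of second moments, by
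\begin{equation}\label{defTau} d\tau_{z}(e) := m(L(z,e)) \, d\sigma(e) \quad \text{and} \quad \Sigma(z) := \int_{S} e \otimes e \, d\tau_{z}(e). \end{equation}
The measure $\tau_{z}$ describes the directions of the chords through $z$, with the weights that will arise in Section \ref{s:decomposition}.

\begin{proposition}\label{modelProp}
There is a homeomorphism $T_{0} \colon \bar{B} \to \bar{B}$ which is $C^{1}$ in $B \setminus \{0\}$ and has the following properties. Write $H := DT_{0}$.
\begin{itemize}
\item[(i)] $T_{0}(x) = x$ for $x \in S$.
\item[(ii)] $H(z)$ is symmetric and positive definite for $z \in B \setminus \{0\}$, and $\int_{B} \det H = |B|$.
\item[(iii)] For $z \in B \setminus \{0\}$, the matrix $\Sigma(z)$ is a positive multiple of $H(z)^{-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{defL}, the function $L$ is smooth, and it is bounded away from zero when $z$ stays in a compact subset of $B$. So $\Sigma \in C^{1}(B)$, and $\Sigma(z)$ is positive definite. Moreover $L(z + te,e)$ does not depend on $t$, which means that $\langle e,\nabla_{z}L(z,e) \rangle = 0$. Differentiating under the integral sign,
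\begin{equation}\label{divFree} \operatorname{div} \Sigma(z) = \int_{S} m'(L(z,e)) \langle e,\nabla_{z}L(z,e) \rangle \, e \, d\sigma(e) = 0. \end{equation}

Next, $\Sigma(Oz) = O\Sigma(z)O^{T}$ for $O \in O(d)$. Writing $r = |z|$ and $\hat{z} = z/r$, it follows that
\[ \Sigma(z) = a(r) \, \hat{z} \otimes \hat{z} + b(r)(I - \hat{z} \otimes \hat{z}), \qquad 0 < r < 1, \]
for some positive functions $a,b \in C^{1}((0,1))$. Since $\operatorname{div}(\hat{z} \otimes \hat{z}) = (d - 1)\hat{z}/r$, the equation \eqref{divFree} becomes
\begin{equation}\label{ode} ra'(r) = (d - 1)(b(r) - a(r)). \end{equation}

We also need the behaviour of $a$ at the endpoints. Writing $e^{1}$ for the first coordinate of $e$,
\[ a(r) = \int_{S} (e^{1})^{2} \, m\Big(2\sqrt{1 - r^{2} + r^{2}(e^{1})^{2}}\Big) \, d\sigma(e). \]
The argument $L$ of $m$ satisfies $2|e^{1}| \leq L \leq 2$. Hence the integrand is at most $\tfrac{1}{4}w(L)L^{d - 2} \leq 2^{d - 4}\|w\|_{\infty}$. By dominated convergence, $a$ extends to a continuous and strictly positive function on $[0,1]$.

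Now define
\[ g(r) := r\left(\frac{a(r)}{a(1)}\right)^{1/(d - 1)}, \qquad T_{0}(z) := g(|z|)\hat{z}, \qquad T_{0}(0) := 0. \]
Then $g \in C([0,1])$, $g(0) = 0$ and $g(1) = 1$. By \eqref{ode},
\begin{equation}\label{gPrime} g'(r) = \frac{g(r)}{r}\left(1 + \frac{ra'(r)}{(d - 1)a(r)}\right) = \frac{g(r)}{r} \cdot \frac{b(r)}{a(r)} > 0, \qquad 0 < r < 1. \end{equation}
So $T_{0}$ is a homeomorphism of $\bar{B}$ satisfying (i), and
\[ H(z) = g'(r) \, \hat{z} \otimes \hat{z} + \frac{g(r)}{r}(I - \hat{z} \otimes \hat{z}) \]
is symmetric and positive definite. In polar coordinates,
\[ \int_{B} \det H = d|B| \int_{0}^{1} g'(r)g(r)^{d - 1} \, dr = |B|, \]
which proves (ii). Finally, \eqref{gPrime} says that $ag' = bg/r$. Therefore $\Sigma(z)H(z) = (b(r)g(r)/r)I$, and (iii) follows.
\end{proof}

\begin{ex}
For logarithmic capacity in $\R^{3}$ we have $w \equiv 1$, and
\[ T_{0}(z) = \left( \int_{0}^{1} \frac{2t^{2} \, dt}{\sqrt{1 - |z|^{2} + |z|^{2}t^{2}}} \right)^{1/2} z. \]
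\end{ex}

Let $x,y \in S$ with $x \neq \pm y$, so that the chord $[y,x]$ avoids the origin. The function $t \mapsto \langle T_{0}(y + te_{xy}),e_{xy} \rangle$ is continuous on $[0,|x - y|]$, and it is $C^{1}$ in the interior, with positive derivative $H[e_{xy}]$. By Proposition \ref{modelProp}(i), its total increment is $|x - y|$. Consequently
\begin{equation}\label{defPi} d\pi_{xy}(z) := \frac{H(z)[e_{xy}]}{|x - y|} \, d\cH^{1}|_{[y,x]}(z) \end{equation}
is a probability measure.

\subsection{The transport map and its boundary values}\label{s:transport}
Apply Theorem \ref{brenier} with $\rho := \det H$. This is allowed by Proposition \ref{modelProp}(ii), since $|K| = |B|$. We obtain a convex function $\psi$, whose pointwise Hessian satisfies
\begin{equation}\label{sameDet} \det A(z) = \det H(z) \qquad \text{for a.e. } z \in B. \end{equation}
For these $z$, and for $e \in S$, set
\[ f(z,e) := \frac{A(z)[e]}{H(z)[e]} \in (0,\infty). \]
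For the remaining $z \in B$, which we may take to form a Borel null set, put $f(z,e) := 1$.

Since $\rho > 0$ a.e., the set $Z \subset B$ of points where $\psi$ is differentiable and $\nabla \psi \in K$ has full measure. In particular $\psi$ is Lipschitz, and it extends to a continuous convex function on $\bar{B}$. Let
\[ G := \overline{\{(z,\nabla \psi(z)) : z \in Z\}} \subset \bar{B} \times K. \]
This set is compact, so its projection to the first factor is all of $\bar{B}$. Passing to the limit in the tangent plane inequality for $\psi$, we get
\begin{equation}\label{subgradient} \psi(z') \geq \psi(z) + \langle \xi,z' - z \rangle, \qquad (z,\xi) \in G, \, z' \in \bar{B}. \end{equation}
For $x \in S$, let $T(x)$ be the lexicographically smallest point of the non-empty compact set $\{\xi : (x,\xi) \in G\}$. This defines a Borel map $T \colon S \to K$, which will be the map in Theorem \ref{mainTechnical}. We record two of its properties.

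\begin{lemma}\label{incrementLemma}
For $(\sigma \times \sigma)$-almost all $(x,y)$,
\[ \langle T(x) - T(y),e_{xy} \rangle \geq |x - y| \int f(z,e_{xy}) \, d\pi_{xy}(z). \]
\end{lemma}

\begin{proof}
By Lemma \ref{chordLemma}, we may assume that $x \neq \pm y$, and that \eqref{taylor} and \eqref{sameDet} hold at $\cH^{1}$-almost every point of $[y,x]$. Abbreviate $e := e_{xy}$ and $L := |x - y|$, and consider the convex function
\[ \varphi(t) := \psi(y + te), \qquad t \in [0,L]. \]
By \eqref{subgradient}, applied at the two endpoints, $\langle T(y),e \rangle \leq \varphi'(0+)$ and $\varphi'(L-) \leq \langle T(x),e \rangle$. The increasing function $\varphi'$ has a derivative $\varphi''$ almost everywhere, and the increment of $\varphi'$ is at least the integral of $\varphi''$. Hence
\[ \langle T(x) - T(y),e \rangle \geq \int_{0}^{L} \varphi''(t) \, dt. \]
At every $t$ where $\varphi''(t)$ exists, $\varphi$ has a second order Taylor expansion with quadratic coefficient $\varphi''(t)/2$. Comparing with \eqref{taylor}, we find that $\varphi''(t) = A(y + te)[e]$ for a.e. $t$. The lemma now follows from the definitions of $f$ and $\pi_{xy}$.
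\end{proof}

\begin{lemma}\label{rigidityLemma}
Suppose that $T(x) = x + v$ for $\sigma$-almost all $x \in S$, where $v \in \R^{d}$. Then $|K \triangle (B + v)| = 0$.
\end{lemma}

\begin{proof}
Fix $z \in Z$, and write $\zeta := \nabla \psi(z) - v$. Adding the inequalities \eqref{subgradient} for the points $(z,\nabla \psi(z))$ and $(x,T(x))$ of $G$, we obtain
\[ \langle \zeta - x,z - x \rangle \geq 0 \]
for almost all $x \in S$. By continuity, this holds for all $x \in S$. If $|\zeta| > 1$, the open segment between $z$ and $\zeta$ contains a point $x \in S$, and for this point the inner product is negative. Hence $|\zeta| \leq 1$.

We have shown that $\nabla \psi \in \bar{B} + v$ almost everywhere. Since $\nabla \psi$ pushes $\rho \, dz$ forward to Lebesgue measure on $K$, it follows that $|K \setminus (B + v)| = 0$. Finally, recall that $|K| = |B|$.
\end{proof}

\section{Energy estimates for $T\sigma$}\label{s:decomposition}

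\subsection{Kernel decomposition}
We now carry out the splitting discussed in Section \ref{s:outline}. For $x,y \in S$, let
\[ U(x,y) := -\log |T(x) - T(y)|. \]
The principal kernel is
\begin{equation}\label{defP} P(x,y) := -\log |x - y| - \int \log f(z,e_{xy}) \, d\pi_{xy}(z), \end{equation}
and the remainder is $R := U - P$. The two lemmas below show that these kernels are finite almost everywhere, and contain everything we need to know about them.

\begin{lemma}\label{PLemma}
The integral in \eqref{defP} converges absolutely for almost all $(x,y)$. The function $w(|x - y|)(P(x,y) + \log |x - y|)$ lies in $L^{1}(\sigma \times \sigma)$, and
\[ \iint w(|x - y|)\big(P(x,y) + \log |x - y|\big) \, d\sigma(x) \, d\sigma(y) \leq 0. \]
\end{lemma}

\begin{lemma}\label{RLemma}
For almost all $(x,y)$, we have $R(x,y) \leq 0$. For almost all $(x,y)$ with $R(x,y) = 0$, the vector $T(x) - T(y)$ is a positive multiple of $x - y$.
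\end{lemma}

The proof of Lemma \ref{PLemma} is based on the following inequality for matrices.

\begin{lemma}\label{matrixLemma}
Let $A,H$ be positive definite symmetric matrices with $\det A = \det H$. Let $\tau$ be a finite measure on $S$ such that $\int e \otimes e \, d\tau(e) = cH^{-1}$ for some $c > 0$. Then
\[ \int_{S} H[e] \log \frac{A[e]}{H[e]} \, d\tau(e) \geq 0. \]
\end{lemma}

\begin{proof}
Let $v_{1},\ldots,v_{d}$ be an orthonormal basis of eigenvectors of $H^{-1/2}AH^{-1/2}$, with eigenvalues $\lambda_{1},\ldots,\lambda_{d} > 0$. Then $\lambda_{1} \cdots \lambda_{d} = 1$. Writing $q_{j}(e) := \langle H^{1/2}e,v_{j} \rangle^{2}$, we have
\[ H[e] = \sum_{j} q_{j}(e) \quad \text{and} \quad A[e] = \sum_{j} \lambda_{j}q_{j}(e). \]
By the concavity of the logarithm,
\[ H[e] \log \frac{A[e]}{H[e]} \geq \sum_{j} q_{j}(e) \log \lambda_{j}. \]
The hypothesis on $\tau$ gives $\int q_{j} \, d\tau = cH^{-1}[H^{1/2}v_{j}] = c$ for every $j$. So the right hand side integrates to $c\log(\lambda_{1} \cdots \lambda_{d}) = 0$.
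\end{proof}

\begin{remark}\label{rem:limit}
For $s > 0$ one would like to replace $\log t$ by $1 - t^{-s}$ in Lemma \ref{matrixLemma}. The resulting statement is false. To see this, take $H = I$, let $A \neq I$ be diagonal with determinant one, and let $\tau$ be the counting measure on the standard basis.
\end{remark}

\begin{proof}[Proof of Lemma \ref{PLemma}]
Let $\log_{\pm}$ be the positive and negative parts of the logarithm, and define
\[ J_{\pm} := \iint w(|x - y|) \int \log_{\pm} f(z,e_{xy}) \, d\pi_{xy}(z) \, d\sigma(x) \, d\sigma(y) \in [0,\infty]. \]
All the claims will follow once we show that $J_{-} \leq J_{+} < \infty$.

By Lemma \ref{incrementLemma}, we have $\int f \, d\pi_{xy} \leq \diam(K)/|x - y|$ for almost all $(x,y)$. Using $\log_{+}t \leq 2\sqrt{t}$ and the Cauchy--Schwarz inequality, we deduce that
\[ J_{+} \leq 2\|w\|_{\infty}\diam(K)^{1/2} \iint |x - y|^{-1/2} \, d\sigma(x) \, d\sigma(y) < \infty. \]

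Next, insert the definition \eqref{defPi} of $\pi_{xy}$, and apply Lemma \ref{chordLemma} to
\[ F(z,e) := \frac{w(L(z,e))}{L(z,e)} \, H(z)[e] \log_{\pm}f(z,e). \]
Recalling \eqref{defTau}, and that $m(L) = w(L)L^{d - 4}$, the result is
\begin{equation}\label{Jpm} J_{\pm} = c_{d} \int_{B} \left( \int_{S} H(z)[e] \log_{\pm} \frac{A(z)[e]}{H(z)[e]} \, d\tau_{z}(e) \right) dz. \end{equation}
For a.e. $z \in B$, the triple $A(z),H(z),\tau_{z}$ satisfies the hypotheses of Lemma \ref{matrixLemma}, by \eqref{sameDet} and Proposition \ref{modelProp}(iii). For such $z$, both inner integrals in \eqref{Jpm} are finite, and the one with $\log_{-}$ is at most the one with $\log_{+}$. Integrating over $B$ gives $J_{-} \leq J_{+}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{RLemma}]
By Lemma \ref{incrementLemma} and Jensen's inequality for the probability measure $\pi_{xy}$, almost all pairs $(x,y)$ satisfy
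\begin{align*} |T(x) - T(y)| & \geq \langle T(x) - T(y),e_{xy} \rangle \geq |x - y| \int f(z,e_{xy}) \, d\pi_{xy}(z) \\
& \geq |x - y| \exp \left( \int \log f(z,e_{xy}) \, d\pi_{xy}(z) \right) = e^{-P(x,y)} > 0. \end{align*}
This says that $U(x,y) \leq P(x,y) < \infty$. If $R(x,y) = 0$, then the first inequality in the chain is an equality, and $T(x) - T(y)$ is a positive multiple of $e_{xy}$.
\end{proof}

\subsection{Proof of Theorem \ref{mainTechnical}}
The integrand in \eqref{expansion} equals
\begin{equation}\label{split} -w(|x - y|)\big(P(x,y) + \log |x - y|\big) - w(|x - y|)R(x,y). \end{equation}
By Lemma \ref{PLemma}, the first term is integrable and has non-negative integral. By Lemma \ref{RLemma}, the second term is non-negative. On the other hand, the sum is bounded above by the integrable function $\|w\|_{\infty}\log_{+}(\diam(K)/|x - y|)$. Hence the integral in \eqref{expansion} converges absolutely, and $D_{w}(T) \geq 0$.

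It remains to show that if $D_{w}(T) = 0$, then $K$ is a ball up to a null set. In this case both terms in \eqref{split} have integral zero. Since $w > 0$, we get $R = 0$ almost everywhere. By Lemma \ref{RLemma}, $T(x) - T(y)$ is a positive multiple of $x - y$ for almost all $(x,y)$.

By Fubini's theorem, we may fix distinct points $x_{0},x_{1} \in S$ and $\lambda > 0$ such that $T(x_{1}) - T(x_{0}) = \lambda(x_{1} - x_{0})$, and such that for almost all $x \in S$,
\[ T(x) - T(x_{i}) = \lambda_{i}(x)(x - x_{i}), \qquad i \in \{0,1\}, \]
with scalars $\lambda_{i}(x)$. Subtracting these two equations gives
\[ (\lambda_{0}(x) - \lambda)(x - x_{0}) = (\lambda_{1}(x) - \lambda)(x - x_{1}). \]
Three distinct points of a sphere are never collinear, so $\lambda_{0}(x) = \lambda$. In other words, $T(x) = \lambda x + v$ almost everywhere, where $v := T(x_{0}) - \lambda x_{0}$. Now
\[ 0 = D_{w}(T) = \log \lambda \iint w(|x - y|) \, d\sigma(x) \, d\sigma(y), \]
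so $\lambda = 1$. Lemma \ref{rigidityLemma} shows that $|K \triangle (B + v)| = 0$, and the proof is complete. \qed

\section{Comparison with Newtonian capacity}\label{s:ratio}

In this section $d \geq 5$ and $0 < s \leq d - 4$. We will test $V_{s}(K)$ with the Newtonian equilibrium measure of $K$. The point is that the $s$-energy of a measure can be written in terms of its Newtonian potential, and the Newtonian potential \eqref{newton} of $\sigma$ is symmetric decreasing, although $\sigma$ is not. For a measure $\mu$, write
\[ N\mu(x) := \int |x - y|^{2 - d} \, d\mu(y). \]

\begin{lemma}\label{energyLemma}
There is a constant $c = c(d,s) > 0$ such that every compactly supported probability measure $\mu$ satisfies
\[ \cE_{s}(\mu) = \begin{cases} c\int (N\mu)^{2} \, dx, & s = d - 4, \\[2pt] c\iint N\mu(x) \, N\mu(y) \, |x - y|^{-s - 4} \, dx \, dy, & 0 < s < d - 4. \end{cases} \]
\end{lemma}

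\begin{proof}
The Riesz composition formula \cite[Chapter I, \S 1]{Lk} states that the convolution of $|x|^{\alpha - d}$ and $|x|^{\beta - d}$ is a positive multiple of $|x|^{\alpha + \beta - d}$, whenever $\alpha,\beta > 0$ and $\alpha + \beta < d$. Apply it with $\alpha = \beta = 2$. If $s < d - 4$, apply it once more with $\alpha = 4$ and $\beta = d - 4 - s$. The lemma then follows from Tonelli's theorem.
\end{proof}

\begin{lemma}\label{levelLemma}
Let $K$ be compact with $\cpc_{d - 2}(K) = 1$, and let $\omega$ be its $(d - 2)$-equilibrium measure. Then
\[ |\{N\omega > t\}| \leq |\{N\sigma > t\}|, \qquad t > 0. \]
\end{lemma}

\begin{proof}
By Theorem \ref{classical}(iii), we have $N\omega \leq 1$, so we may assume that $t < 1$. Let $F \subset \{N\omega > t\}$ be compact with $|F| > 0$, and let $\omega_{F}$ be its $(d - 2)$-equilibrium measure. By Theorem \ref{classical}(iii) and Theorem \ref{szego},
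\[ t \leq \int N\omega \, d\omega_{F} = \int N\omega_{F} \, d\omega \leq \cpc_{d - 2}(F)^{2 - d} \leq \left( \frac{|F|}{|B|} \right)^{(2 - d)/d}. \]
Thus $|F| \leq |B|t^{-d/(d - 2)}$, and the right hand side equals $|\{N\sigma > t\}|$ by \eqref{newton}. Take the supremum over $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ratio}]
There is nothing to prove if $\cpc_{d - 2}(K) = 0$. By scaling, we may therefore assume that $\cpc_{d - 2}(K) = 1 = \cpc_{d - 2}(\bar{B})$. Let $\omega$ be as in Lemma \ref{levelLemma}. That lemma says that the symmetric decreasing rearrangement of $N\omega$ is bounded from above by $N\sigma$.

If $s = d - 4$, Lemma \ref{energyLemma} immediately gives $\cE_{s}(\omega) \leq \cE_{s}(\sigma)$. If $s < d - 4$, the same conclusion follows from Lemma \ref{energyLemma} and the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}. In both cases, by Theorem \ref{classical}(i),
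\[ V_{s}(K) \leq \cE_{s}(\omega) \leq \cE_{s}(\sigma) = V_{s}(\bar{B}). \]
Hence $\cpc_{s}(K) \geq \cpc_{s}(\bar{B})$, as required.
\end{proof}

\end{document}
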